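\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newcommand{\Section}[1]{\section{#1}\setcounter{equation}{0}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\ord}{ord}
\newcommand{\x}{\mathbf x}
\newcommand{\F}{\mathcal F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Squarefree density of ternary quartic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F\in\Z[x_1,x_2,x_3]$ be a form which has no repeated factor and no irreducible factor of degree greater than four. We show, unconditionally, that
\[
\card\{\x\in\Z^3\cap[-B,B]^3:\F(\x)\text{ squarefree}\}=8B^3\mathfrak S_\F+O\big(B^{3-\frac1{135}+\eps}\big),
\]
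where $\mathfrak S_\F$ is the expected product of local densities. This settles the squarefree density conjecture in cubes for ternary quartic forms. The corresponding formula holds when the variables are primes.
\end{abstract}
\maketitle

\Section{Introduction and Statement of Results}

\noindent Kowalski and Vaughan \cite{KV}, prompted by the work of Bhargava \cite{MB} and of Bhargava, Shankar and Wang \cite{BSW}, ask how often an integral form of degree $d$ in $s$ variables is squarefree. For such a form $\F$ put
\[
N_\F(\mathbf P)=\sum_{\substack{\x\in\Z^s\\|x_j|\le P_j}}\mu\big(|\F(\x)|\big)^2,
\qquad
\mathfrak S_\F=\prod_p\left(1-\frac{\rho_\F(p^2)}{p^{2s}}\right),
\]
where $\mu(0)=0$ and $\rho_\F(m)$ is the number of solutions of $\F(\x)\equiv0\pmod m$. The conjecture is that
\begin{equation}\label{eq:conj}
N_\F(\mathbf P)=\big(2^s\mathfrak S_\F+o(1)\big)P_1\cdots P_s.
\end{equation}
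They prove this whenever $\mathfrak S_\F=0$, and Lapkova and Xiao \cite{LX2} prove it for $d=3$ in boxes with equal sides. For binary forms, Greaves \cite{GG} reached degree six. The first case which these results leave open is $d=4$, $s=3$, and that is the case which we treat.

We call a non-constant form \emph{reduced} when it has no repeated non-constant factor.

\begin{theorem}\label{thm:main}
Suppose that $\F\in\Z[x_1,x_2,x_3]$ is a reduced form, each of whose irreducible factors over $\mathbb Q$ has degree at most $4$. Then, for $1\le P_1,P_2,P_3\le B$,
\[
N_\F(\mathbf P)=8P_1P_2P_3\mathfrak S_\F+O\big(B^{3-\frac1{135}+\eps}\big).
\]
Moreover $\mathfrak S_\F>0$ unless the square of some prime divides every value of $\F$.
\end{theorem}

Nothing is assumed about the singularities or the symmetries of the curve $\F=0$. The theorem applies, for instance, to
\[
x_1^4+x_2^4+x_3^4\quad\text{and}\quad x_1^3x_2+x_2^3x_3+x_3^3x_1.
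\]
It also applies to the discriminant of a net of binary cubic forms, and to the determinant of a net of $4\times4$ matrices, whenever these are reduced. The proof saves enough to allow prime variables.

\begin{corollary}\label{cor:primes}
Let $\F$ be as in Theorem \ref{thm:main}, and let $\rho^*_\F(m)$ be the number of solutions of $\F(\x)\equiv0\pmod m$ with $(x_1x_2x_3,m)=1$. Then, for every fixed $A>0$ and $B\ge2$,
\[
\sum_{p_1,p_2,p_3\le B}\mu\big(|\F(p_1,p_2,p_3)|\big)^2
=\pi(B)^3\prod_p\left(1-\frac{\rho^*_\F(p^2)}{\phi(p^2)^3}\right)+O\left(\frac{B^3}{(\log B)^A}\right).
\]
\end{corollary}

Earlier asymptotic formulae for quartics in several variables have required a special shape or many variables. Kowalski and Vaughan \cite{KV} treat $cx_1^4$ plus a cubic form in the other variables, with $x_1$ in a shorter range, and Sanjaya and Wang \cite{SW} treat $x_1^4+x_2^3$. Xiao \cite{SX2} treats forms which split into linear factors over $\mathbb C$, and the arguments of \cite{MB,BSW} depend on a large group of symmetries. The circle method, in the work of Destagnol and Sofos \cite{DS}, covers non-singular quartic forms when $s\ge17$. For a general quartic, \cite{LX2} gives the density of cubefree values only. For polynomials in two variables there are also lower bounds due to Hooley \cite{CH} and Browning \cite{TB}.

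Quartics in one variable are the subject of a recent preprint \cite{OA}. We do not use it, and its estimates are not uniform in the coefficients. Poonen \cite{BP} deduces a form of (\ref{eq:conj}) for all degrees from the $abc$ conjecture, but only when one side of the box tends to infinity before the others. Thus his conditional theorem does not contain Theorem \ref{thm:main}.

The difficulty is that $p^2$ may divide $\F(\x)$ for primes $p$ as large as $B^2$, whereas the simple sieve stops at about $B$. Write $|\x|=\max_j|x_j|$. Let $M_\F(B,P)$ be the number of primitive $\x\in\Z^3$ such that $|\x|\le B$, $\F(\x)\ne0$, and $p^2\mid\F(\x)$ for some prime $p$ with $P<p\le2P$. We prove two bounds for this. The first holds in every degree.

\begin{theorem}\label{thm:middle}
Suppose that $\F$ is a reduced integral ternary form and $1\le P\le B^{3/2}$. Then
\[
M_\F(B,P)\ll B^{3+\eps}P^{-1}+B^{2+\eps}P^{2/3}.
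\]
\end{theorem}

\begin{theorem}\label{thm:large}
Suppose that $\F$ is a reduced integral ternary quartic form, $B\ge1$ and $P\ge B^{7/5}$. Put
\begin{equation}\label{eq:W}
W=(B^4P)^{1/(4\sqrt2)}.
\end{equation}
Then
\[
M_\F(B,P)\ll B^{4+\eps}P^{-2}W(B+W)+B^{8/3+\eps}.
\]
\end{theorem}

The first bound is useful up to $P=B^{3/2-\delta}$, and the second from $P=B^{1.485}$ onwards. The two ranges therefore overlap, though only narrowly.

Theorem \ref{thm:middle} extends to three variables the lattice method of Greaves \cite{GG}. The solutions modulo $p^2$ above a smooth point of the curve modulo $p$ lie in a single lattice, of determinant $p^3$. Lattices of this kind were used by Heath-Brown \cite{HB1} in counting the zeros of ternary forms.

For Theorem \ref{thm:large} we count points on the surfaces $\F(\x)=ay^2$, which for non-singular $\F$ are del Pezzo surfaces of degree two. The known uniform bounds for these have exponent greater than $2$ (see \cite{GKMS}). Even the exponent $2$ would be useful only for $P>B^{3/2+\delta}$, and so would leave a gap. We pass below $2$ by exploiting the fact that $y$ is much smaller than its natural size $B^2$. The tool is Heath-Brown's determinant method for unequal boxes \cite{HB2}, in the global form due to Salberger \cite{PS}, which Xiao \cite{SX1} carried over to weighted projective spaces. Since $y$ is prime in our problem, the points avoid the branch curve modulo every auxiliary prime, and this permits a short direct treatment.

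We do not obtain (\ref{eq:conj}) for inhomogeneous quartics, for quartic forms with $s\ge4$, or for very unequal sides. In $s$ variables there are about $P^{s-1}$ lattices, so the first argument ends at $P=B^{s/(s-1)}$.

Throughout, $\eps$ is an arbitrary positive number, and $p$ and $q$ are primes. Implied constants may depend on $\eps$, $A$ and the fixed forms, but on nothing else unless we say so. A unimodular change of variables preserves primitivity and $\rho_\F$, and changes $B$ by at most a constant factor. By such a change we can make the coefficient of $x_1^d$ in a form $\F$ of degree $d$ non-zero. If $\F$ is reduced, it is then coprime to $\partial\F/\partial x_1$.

\Section{Lemmata}

\noindent Our first lemma combines Theorems 3 and 5 of Heath-Brown \cite{HB2}.

\begin{lemma}\label{lem:HB}
Let $\Gamma$ be either a curve of degree $e$ in $\mathbb P^2$ which is defined and irreducible over $\mathbb Q$, or a geometrically irreducible curve of degree $e$ in $\mathbb P^3$. Then $\Gamma$ has $O(H^{2/e+\eps})$ rational points of height at most $H$. The implied constant depends only on $e$ and $\eps$.
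\end{lemma}

\begin{lemma}\label{lem:quartic}
Suppose that $f$ is a binary quartic form with rational coefficients which is not a square in $\mathbb C[u,v]$. Then the integer solutions of
\[
f(u,v)=y^2,\qquad 0<\max(|u|,|v|)\le Y,\qquad |y|\le Y^2
\]
give rise to $O(Y^{1+\eps})$ ratios $u:v$, uniformly in $f$.
\end{lemma}

\begin{proof}
The points $(u^2:uv:v^2:y)$ with $f(u,v)=y^2$ form a curve in $\mathbb P^3$, which is irreducible because $f$ is not a square. The curve does not contain $(0:0:0:1)$, and projection from this point maps it with degree $2$ onto a conic. Hence it has degree $4$. Now apply Lemma \ref{lem:HB} with $H=Y^2$.
\end{proof}

\begin{lemma}\label{lem:lattice}
If a lattice $\Lambda\subset\mathbb R^3$ of rank $r$ contains $r$ linearly independent vectors with $|\x|\le B$, then it has $O(B^r/\det\Lambda)$ vectors with $|\x|\le B$. In particular, if $\mathbf z\in\Z^3$ is primitive, then there are $O(1+B^2/|\mathbf z|)$ primitive $\x\in\Z^3$ with $\mathbf z\cdot\x=0$ and $|\x|\le B$.
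\end{lemma}

\begin{proof}
Take a Minkowski reduced basis $\mathbf b_1,\ldots,\mathbf b_r$. Then $|\mathbf b_i|\ll B$, $\prod|\mathbf b_i|\asymp\det\Lambda$, and the coefficient of $\mathbf b_i$ in any of the vectors counted is $O(B/|\mathbf b_i|)$. For the second part, the lattice $\Z^3\cap\mathbf z^\perp$ has determinant $\asymp|\mathbf z|$, and a lattice of rank one has at most two primitive vectors.
\end{proof}

Next we need a simple version of Ekedahl's sieve \cite{TE}.

\begin{lemma}\label{lem:gcd}
Let $\mathcal G$ and $\mathcal H$ be fixed coprime integral ternary forms, and let $L\ge1$. The number of $\x$ with $|\x|\le B$ for which $\mathcal G(\x)$ and $\mathcal H(\x)$ have a common prime factor $p>L$ is
\[
\ll B^{3+\eps}L^{-1}+B^{2+\eps}.
\]
\end{lemma}

\begin{proof}
We may suppose that $L$ is large, that neither form is constant, and that each contains a pure power of $x_1$. Their resultant with respect to $x_1$ is a non-zero form in $x_2,x_3$. It vanishes at $O(B)$ pairs, and these contribute $O(B^2)$. Each other pair allows $O(B^\eps)$ primes $p$, and each $p$ allows $O(1+B/L)$ values of $x_1$.
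\end{proof}

\begin{lemma}\label{lem:rho}
If $\F$ is a reduced ternary form, then $\rho_\F(p^2)\ll p^4$. Consequently $\rho_\F(m^2)\ll m^{4+\eps}$ for squarefree $m$.
\end{lemma}

\begin{proof}
We may suppose that $p$ is large and that $\F$ contains a pure power of $x_1$. There are $O(p^2)$ zeros of $\F$ modulo $p$. On taking a resultant we see that $O(p)$ of them are also zeros of $\partial\F/\partial x_1$. Each of these has at most $p^3$ lifts to a zero modulo $p^2$, and each of the others has $p^2$. The second assertion follows by multiplicativity.
\end{proof}

When $\F$ is a quartic, we call a line in $\mathbb P^2(\mathbb C)$ \emph{exceptional} if the restriction of $\F$ to it is the square of a complex quadratic form, possibly zero.

\begin{lemma}\label{lem:lines}
Let $\F$ be a reduced integral ternary quartic form. Either there are only finitely many exceptional lines, or a unimodular change of variables takes $\F$ to a binary form $f(x_1,x_2)$ with non-zero discriminant.
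\end{lemma}

\begin{proof}
An exceptional line is a component of the curve $\F=0$, or passes through a singular point, or is tangent at two smooth points, or has contact of order four at a smooth point. Over $\mathbb C$ a reduced plane curve has only finitely many components, singular points, bitangents and inflexional tangents. So we may suppose that infinitely many exceptional lines pass through one point $\sigma$.

Choose complex coordinates with $\sigma=(0:0:1)$. If $\F$ involves $x_3$, then it is a non-constant squarefree polynomial in $x_3$ over $\mathbb C(x_1,x_2)$. It then has a simple zero on all but finitely many of the lines through $\sigma$, which is a contradiction. Hence the curve consists of four distinct lines through $\sigma$. Being the only singular point, $\sigma$ is rational, and we can move it to $(0:0:1)$ by a unimodular change of variables.
\end{proof}

\Section{Proof of Theorem \ref{thm:middle}}

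\noindent Let $d$ be the degree of $\F$. We may suppose that $P$ is large and that the coefficient of $x_1^d$ is non-zero. By Lemma \ref{lem:gcd}, the $\x$ for which some $p>P$ divides both $\F(\x)$ and $\partial\F/\partial x_1(\x)$ make an acceptable contribution. By Lemma \ref{lem:lattice}, the number of primitive $\x$ which satisfy $\mathbf z\cdot\x=0$ for some primitive $\mathbf z$ with $|\mathbf z|\le P^{1/3}$ is
\[
\ll\sum_{0<|\mathbf z|\le P^{1/3}}\left(1+\frac{B^2}{|\mathbf z|}\right)\ll P+B^2P^{2/3},
\]
and this is also acceptable. We discard both sets.

Sort the remaining $\x$ according to a prime $p\in(P,2P]$ with $p^2\mid\F(\x)$, and the image of $\x$ in $\mathbb P^2(\mathbb F_p)$. The image lies on the curve $\F=0$, which has $O(p)$ points. So there are $O(P^2)$ sets to consider.

Let $\mathcal S$ be one of them, fix $\x_0\in\mathcal S$, and write $\mathbf g=\nabla\F(\x_0)$. Thus $p\nmid\mathbf g$. Define
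\[
\Lambda=\{\x\in\Z\x_0+p\Z^3:\ \mathbf g\cdot\x\equiv0\pmod{p^2}\}.
\]
The lattice $\Z\x_0+p\Z^3$ has determinant $p^2$. By Euler's identity $\mathbf g\cdot\x_0=d\F(\x_0)\equiv0\pmod{p^2}$, so $\x\mapsto\mathbf g\cdot\x$ maps this lattice onto $p\Z/p^2\Z$. Hence
\[
\det\Lambda=p^3.
\]
If $\x\in\mathcal S$, then $\x=\lambda\x_0+p\mathbf u$ with $p\nmid\lambda$, and
\[
0\equiv\F(\x)\equiv\lambda^d\F(\x_0)+p\lambda^{d-1}\mathbf g\cdot\mathbf u\equiv\lambda^{d-1}\mathbf g\cdot\x\pmod{p^2}.
\]
Therefore $\mathcal S\subset\Lambda$.

If $\mathcal S$ spans a space of dimension one, then $\card\mathcal S\le2$. If it spans $\mathbb R^3$, then $\card\mathcal S\ll B^3p^{-3}$ by Lemma \ref{lem:lattice}. Otherwise it spans a plane $\mathbf z^\perp$, where $\mathbf z$ is primitive and $|\mathbf z|>P^{1/3}$. The lattice $\Z^3\cap\mathbf z^\perp$ is a direct summand of $\Z^3$, so its image in $\mathbb F_p^3$ has dimension two. The image of $\Lambda$ has dimension one. Hence $\Lambda\cap\mathbf z^\perp$ has index at least $p$ in $\Z^3\cap\mathbf z^\perp$, and Lemma \ref{lem:lattice} gives
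\[
\card\mathcal S\ll\frac{B^2}{p|\mathbf z|}\ll B^2P^{-4/3}.
\]
The total over all $\mathcal S$ is therefore
\[
\ll P^2\big(1+B^3P^{-3}+B^2P^{-4/3}\big)\ll B^3P^{-1}+B^2P^{2/3},
\]
since $P\le B^{3/2}$. This proves the theorem.

\Section{Proof of Theorem \ref{thm:large}}

\noindent We may suppose that $B$ is large and $0<\eps<1/100$. There is nothing to count unless $P\ll B^2$. After any fixed unimodular change of variables we still have
\begin{equation}\label{eq:ranges}
B^{4/3}\le P\ll B^2,\qquad W\le B^{11/10}.
\end{equation}

\smallskip
\noindent\textbf{The binary case.} Suppose first that $\F=f(x_1,x_2)$, as in Lemma \ref{lem:lines}. Write $(x_1,x_2)=(gu,gv)$ with $g\ge1$ and $(u,v)=1$, and put $Y=B/g$. Since $p>B$, we have $f(u,v)=ap^2$ with $0<|a|\ll Y^4P^{-2}$.

For given $p$, the form $f$ has at most four zeros in $\mathbb P^1(\Z/p^2\Z)$. Two pairs which give the same zero satisfy $p^2\mid uv'-u'v$, and so agree up to sign because $p^2>2B^2$. Thus there are $O(P)$ pairs $u,v$ in all. On the other hand $p\ll Y^2$, so Lemma \ref{lem:quartic}, applied to $f/a$, shows that each $a$ gives $O(Y^{1+\eps})$ pairs. The number of pairs is therefore
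\[
\ll\min\big(P,\,Y^{5+\eps}P^{-2}\big)\le Y^{5/3+\eps}.
\]
Summation over $g$ and $x_3$ gives $M_\F(B,P)\ll B^{8/3+\eps}$, as required.

\smallskip
\noindent\textbf{The surfaces.} From now on we may suppose that there are only finitely many exceptional lines, and that the coefficient of $x_1^4$ is non-zero. The exceptional lines contain $O(B^2)$ of the $\x$, which we discard. For an integer $a$ with $0<|a|\ll B^4P^{-2}$, let $\mathcal X$ be the set of pairs $(\x,y)$ such that
\[
\F(\x)=ay^2,\qquad |\x|\le B,\qquad P<y\le2P,
\]
where $y$ is prime, and $\x$ is primitive and lies on no exceptional line. It suffices to prove that, uniformly in $a$,
\begin{equation}\label{eq:goal}
\card\mathcal X\ll B^{5\eps}W(B+W).
\end{equation}

The discriminant of $\F(u,v,1)$ with respect to $u$ is a non-zero polynomial in $v$. Let $D$ be twice the product of its leading coefficient and the coefficient of $x_1^4$ in $\F$. Call a prime $q$ \emph{good} if $q\le P$ and $q\nmid aD$. Since $y$ is a prime exceeding $P$, we have
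\begin{equation}\label{eq:unit}
q\nmid\F(\x)\qquad\big((\x,y)\in\mathcal X,\ q\text{ good}\big).
\end{equation}
By the \emph{class} of $(\x,y)$ modulo $q$ we mean the orbit of its reduction under the maps $(\x,y)\mapsto(\lambda\x,\lambda^2y)$ with $\lambda\in\mathbb F_q^*$. If $\chi$ is the quadratic character modulo $q$, then the number $n_q$ of classes which occur satisfies
\begin{equation}\label{eq:nq}
n_q\le\sum_{\x\in\mathbb P^2(\mathbb F_q)}\Big(1+\chi\big(a\F(\x)\big)\Big)=q^2+O(q^{3/2}).
\end{equation}
Indeed, for all but $O(1)$ values of $v$ the polynomial $\F(u,v,1)$ is a separable quartic in $u$ modulo $q$, and Weil's bound gives $|\sum_u\chi(\F(u,v,1))|\le3\sqrt q$. When $m$ is a product of distinct good primes, a class modulo $m$ is a choice of one class modulo each prime factor of $m$.

We give $y$ the weight $2$ and each $x_j$ the weight $1$, and we put
\[
\gamma=\frac{2\sqrt2}{3}.
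\]

\begin{lemma}\label{lem:local}
Take $h$ points of $\mathcal X$ which lie in one class modulo a good prime $q$, and $h$ monomials in $\x,y$ of a common weight $T$. Then the determinant $\Delta$ of the values of the monomials at the points satisfies
\[
\ord_q\Delta\ge\gamma h^{3/2}-\tfrac32h.
\]
\end{lemma}

\begin{proof}
Some coordinate, say $x_3$, is prime to $q$ throughout the class. Divide the row belonging to each point by the $q$-adic unit $x_3^T$. The entries become monomials in
\[
u=x_1/x_3,\qquad v=x_2/x_3,\qquad w=y/x_3^2.
\]
These are congruent modulo $q$ to their values $u_0,v_0,w_0$ at the first point. By (\ref{eq:unit}), both $w_0$ and $\F(u_0,v_0,1)$ are units. Since $q$ is odd and $w\equiv w_0\pmod q$, we have
\[
w=w_0\left(\frac{\F(u,v,1)}{\F(u_0,v_0,1)}\right)^{1/2},
\]
where the root is given by the binomial series. Hence each column is given by a single power series in $u-u_0$ and $v-v_0$ with $q$-adic integer coefficients.

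Expand the determinant multilinearly in the columns. A non-zero term uses $h$ distinct monomials in $u-u_0$ and $v-v_0$, and it is divisible by $q$ raised to the sum of their degrees. There are $j(j+1)/2$ monomials of degree less than $j$. So this sum is at least
\[
\sum_{j\ge1}\max\left(0,h-\frac{j(j+1)}2\right)\ge\int_{3/2}^\infty\max\left(0,h-\frac{t^2}2\right)dt\ge\gamma h^{3/2}-\tfrac32h.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:aux}
There is an integer $T^*$, depending only on $\F$ and $\eps$, with the following property. Let $m\le B^{6/5}$ be a product of distinct good primes, possibly $1$, and let $T$ be an integer with
\[
T^*\le T\le B^{6/5},\qquad mT\ge WB^\eps.
\]
Then for each class modulo $m$ there is a non-zero form $R\in\mathbb Q[\x]$ of degree $2T$ which vanishes at every point of $\mathcal X$ in that class.
\end{lemma}

\begin{proof}
We use the monomials
\begin{equation}\label{eq:monomials}
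x_1^{e_1}x_2^{e_2}x_3^{e_3}y^j\qquad(e_1+e_2+e_3+2j=T,\quad e_1\le3).
\end{equation}
Here it is the exponent of $x_1$ which is restricted, so that the small variable $y$ occurs to high powers. For each $j\le T/2$ there are $4(T-2j)+O(1)$ of these monomials. Hence their number $Z$, and the sum $J$ of the exponents of $y$, satisfy
\[
Z=T^2+O(T),\qquad J=\tfrac16T^3+O(T^2).
\]

Take any $Z$ points of $\mathcal X$ in the class, and let $\Delta\in\Z$ be the determinant of the values of the monomials at these points. Suppose that $\Delta\ne0$. We have $|\Delta|\le Z!\,B^{ZT-2J}(2P)^J$. By (\ref{eq:W}), $\frac16\log(B^4P)=\gamma\log W$, and so
\begin{equation}\label{eq:upper}
\log|\Delta|\le\gamma T^3\log W+O\big(T^3+T^2\log B\big).
\end{equation}

If $q\mid m$, then Lemma \ref{lem:local} gives $\ord_q\Delta\ge\gamma T^3-O(T^2)$. Now let $q\le T$ be a good prime which does not divide $m$. Group the rows according to their classes modulo $q$, and let $h_1,h_2,\ldots$ be the sizes of the groups. Take the Laplace expansion of $\Delta$ along these groups and apply Lemma \ref{lem:local} to each minor. By H\"older's inequality and (\ref{eq:nq}),
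\[
\ord_q\Delta\ge\gamma\sum_ih_i^{3/2}-\tfrac32Z\ge\gamma Z^{3/2}n_q^{-1/2}-\tfrac32Z
\ge\frac{\gamma T^3}{q}-O\left(\frac{T^3}{q^{3/2}}+T^2\right).
\]
We have $T\le P$ by (\ref{eq:ranges}), so this applies to every $q\le T$ which does not divide $aDm$. Moreover
\[
\sum_{q\le T}\frac{\log q}q=\log T+O(1),\qquad\sum_{q\le T}\log q\ll T,\qquad\sum_{q\mid aDm}\frac{\log q}q\ll\log\log B.
\]
It follows that
\begin{equation}\label{eq:lower}
\log|\Delta|\ge\gamma T^3\log(mT)-O\big(T^3\log\log B+T^2\log B\big).
\end{equation}
Together, (\ref{eq:upper}) and (\ref{eq:lower}) give
\[
\eps\log B\le\log\frac{mT}W\ll\log\log B+\frac{\log B}T.
\]
This is false when $T^*$ and $B$ are large enough. Hence every such $\Delta$ vanishes.

Thus the matrix of values of the monomials (\ref{eq:monomials}), at all the points of $\mathcal X$ in the class, has rank less than $Z$. This is trivially true if the class has fewer than $Z$ points. So some non-trivial rational linear combination $G(\x,y)$ of the monomials vanishes at all these points. Its degree in $x_1$ is at most $3$, so it is not divisible by $ay^2-\F$. Therefore
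\[
G\equiv G_0(\x)+yG_1(\x)\pmod{ay^2-\F},
\]
where $G_0$ and $G_1$ are rational forms of degrees $T$ and $T-2$, not both zero. The form $R=aG_0^2-\F G_1^2$ vanishes at the points in question, and it is non-zero because $\F$ is reduced.
\end{proof}

\smallskip
\noindent\textbf{A chain of moduli.} We now follow the device of Salberger \cite{PS}. Choose distinct good primes $q_1,q_2,\ldots$ in $(B^\eps,2B^\eps]$, and put $m_0=1$ and $m_i=q_1\cdots q_i$. Stop at the first $r$ for which $m_r\ge WB^\eps$. There are enough such primes, since $r\ll1$ and $aD$ has $O(1)$ prime factors in the interval. We have $m_r\le2WB^{2\eps}\le B^{6/5}$. For $0\le i\le r$ let
\[
T_i=\max\big(T^*,\lceil WB^\eps/m_i\rceil\big),
\]
so that
\begin{equation}\label{eq:Ti}
T_i\ll WB^{2\eps}/m_i,\qquad T_r=T^*.
\end{equation}
For each $i$ and each class modulo $m_i$, fix a form of degree $2T_i$ as in Lemma \ref{lem:aux}. A point $(\x,y)\in\mathcal X$ then determines forms $R_0,R_1,\ldots,R_r$, all of which vanish at $\x$. The form $R_0$ is the same for every point. Choose a factor $H$ of $R_0$, irreducible over $\mathbb Q$, with $H(\x)=0$. There are two cases.

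\smallskip
\noindent\textbf{Case 1.} $H$ fails to divide some $R_i$. Take the least such $i$, so that $i\ge1$ and $H\mid R_{i-1}$. Then $\x$ is a common zero of $R_i$ and of the product of those irreducible factors of $R_{i-1}$ which do not divide $R_i$. These two forms are coprime, so by B\'ezout's theorem they have at most $4T_{i-1}T_i$ common zeros in $\mathbb P^2$. They depend only on the class of the point modulo $m_i$, and by (\ref{eq:nq}) there are $O(m_i^2)$ such classes. Each point of $\mathbb P^2$ arises from at most two elements of $\mathcal X$. Hence, by (\ref{eq:Ti}), this case contributes
\[
\ll\sum_{i=1}^rm_i^2T_{i-1}T_i\ll W^2B^{4\eps}\sum_{i=1}^rq_i\ll W^2B^{5\eps}.
\]

\smallskip
\noindent\textbf{Case 2.} $H$ divides every $R_i$. Since $H\mid R_r$, we have $\deg H\le2T^*$. Since $H\mid R_0$, there are at most $2T_0\ll WB^{2\eps}$ possibilities for the curve $H=0$.

If $\deg H\ge2$, then by Lemma \ref{lem:HB} the curve accounts for $O(B^{1+\eps})$ elements of $\mathcal X$. If $\deg H=1$, then the line $H=0$ is not exceptional. On it one of the $x_j$ is a rational linear combination of the other two, say $u$ and $v$. Thus $\F(\x)=f(u,v)$, where $f$ is not a square in $\mathbb C[u,v]$. The ratio $u:v$ determines $\x$ up to sign, and $y\ll B^2$. So Lemma \ref{lem:quartic}, applied to $f/a$ with $Y$ a constant multiple of $B$, again gives $O(B^{1+\eps})$ elements. Hence this case contributes $O(WB^{1+3\eps})$.

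\smallskip
This establishes (\ref{eq:goal}). The theorem follows on summing over $a$ and replacing $\eps$ by $\eps/5$.

\Section{Proof of Theorem \ref{thm:main}}

\noindent Put $\theta=3-\frac1{135}$. Let $E_\F(B,L)$ be the number of $\x$, not necessarily primitive, such that $|\x|\le B$, $\F(\x)\ne0$, and $p^2\mid\F(\x)$ for some $p>L$. We first show that, for $B,L\ge1$,
\begin{equation}\label{eq:tail}
E_\F(B,L)\ll B^{3+\eps}L^{-1}+B^{\theta+\eps}.
\end{equation}

Suppose to begin with that $\F$ is a reduced quartic. When $P\le B^{67/45}$, Theorem \ref{thm:middle} gives
\[
M_\F(B,P)\ll B^{3+\eps}P^{-1}+B^{\theta+\eps}.
\]
The bound in Theorem \ref{thm:large} decreases as $P$ increases. At $P=B^{67/45}$ we have $W=B^\omega$, where $\omega=247/(180\sqrt2)<0.97031$, and
\[
5-\tfrac{134}{45}+\omega<2.99254<\theta.
\]
Hence $M_\F(B,P)\ll B^{\theta+\eps}$ whenever $P\ge B^{67/45}$. Summing over the $O(\log2B)$ values $P=2^jL\ll B^2$, we see that the primitive $\x$ satisfy the bound (\ref{eq:tail}).

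A general $\x$ has the form $g\x'$, with $\x'$ primitive and $1\le g\le B$. Those $\x$ for which $g$ has a prime factor $p>L$ number
\[
\ll\sum_{L<p\le B}(B/p)^3\ll B^3L^{-2}.
\]
For the others we have $p^2\mid\F(\x')$, so we may apply the bound for primitive vectors with $B/g$ in place of $B$. The sum over $g$ converges, and this proves (\ref{eq:tail}) for reduced quartics.

An irreducible form of degree less than $4$ can be multiplied by linear forms so as to give a reduced quartic. The linear forms vanish at $O(B^2)$ of the $\x$, so (\ref{eq:tail}) holds for such a form as well. Finally, let $\F=c\F_1\cdots\F_n$, where $c\in\Z$ and the $\F_i$ are pairwise coprime irreducible integral forms of degree at most $4$. We may suppose that $L>|c|$. If $p>L$ and $p^2\mid\F(\x)$, then either $p^2$ divides some $\F_i(\x)$, or $p$ divides two of them. Lemma \ref{lem:gcd} covers the second possibility. Thus (\ref{eq:tail}) holds for every $\F$ in the theorem.

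We now pass to composite moduli. Let $S(m)$ be the number of $\x$ such that $|\x|\le B$, $\F(\x)\ne0$ and $m^2\mid\F(\x)$, and put $L=B^{1/4}$. For squarefree $m\le L^2$ we have $m^2\le B$, and so Lemma \ref{lem:rho} gives
\[
S(m)\ll\rho_\F(m^2)(B/m^2)^3\ll B^3m^{\eps-2}.
\]
A squarefree $m>L^2$ has either a prime factor greater than $L$, or a divisor in $(L,L^2]$. Also each $\x$ is counted by $S(m)$ for only $O(B^\eps)$ values of $m$. Hence
\[
\sum_{m>L^2}\mu(m)^2S(m)\ll B^\eps\Big(E_\F(B,L)+\sum_{L<m\le L^2}\mu(m)^2S(m)\Big)\ll B^{\theta+2\eps}.
\]
It follows that, for $1\le V\le B^{1/4}$,
\begin{equation}\label{eq:composite}
\sum_{m>V}\mu(m)^2S(m)\ll B^3V^{\eps-1}+B^{\theta+\eps}.
\end{equation}

We have
\[
N_\F(\mathbf P)=\sum_{m\ge1}\mu(m)\card\{\x:|x_j|\le P_j,\ \F(\x)\ne0,\ m^2\mid\F(\x)\}.
\]
Take $V=B^{1/4}$. By (\ref{eq:composite}), the terms with $m>V$ contribute $O(B^{\theta+\eps})$. For squarefree $m\le V$ we split $\x$ into residue classes modulo $m^2$. Since $\F$ has $O(B^2)$ zeros in the box, the cardinality above is
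\[
\rho_\F(m^2)\prod_{j=1}^3\left(\frac{2P_j}{m^2}+O(1)\right)+O(B^2)
=8P_1P_2P_3\frac{\rho_\F(m^2)}{m^6}+O(B^2m^\eps),
\]
by Lemma \ref{lem:rho}. The same lemma and multiplicativity give
\[
\sum_{m\le V}\mu(m)\frac{\rho_\F(m^2)}{m^6}=\mathfrak S_\F+O(V^{\eps-1}).
\]
Therefore
\[
N_\F(\mathbf P)=8P_1P_2P_3\mathfrak S_\F+O\big(B^2V^{1+\eps}+B^3V^{\eps-1}+B^{\theta+\eps}\big),
\]
which is the required formula. The product $\mathfrak S_\F$ converges absolutely by Lemma \ref{lem:rho}. So it vanishes only if $\rho_\F(p^2)=p^6$ for some $p$.

\Section{Proof of Corollary \ref{cor:primes}}

\noindent We may suppose that $B$ is large. Expand $\mu^2$ as in the previous section, but now take $V=(\log B)^{2A}$. By (\ref{eq:composite}), the terms with $m>V$ contribute $O(B^3(\log B)^{-A})$.

Let $m\le V$ be squarefree. The zeros of $\F$, and the triples in which some $p_j$ divides $m$, number $O(B^{2+\eps})$. Hence, by the Siegel--Walfisz theorem, the number of prime triples with $\F(p_1,p_2,p_3)\ne0$ and $m^2\mid\F(p_1,p_2,p_3)$ is
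\[
\pi(B)^3\frac{\rho^*_\F(m^2)}{\phi(m^2)^3}+O\big(B^3(\log B)^{-3A}\big).
\]
The errors sum to $O(B^3(\log B)^{-A})$. Finally $\rho^*_\F$ is multiplicative, and Lemma \ref{lem:rho} gives $\rho^*_\F(m^2)\phi(m^2)^{-3}\ll m^{\eps-2}$. So the sum over $m\le V$ may be completed to the stated product with an acceptable error.

\end{document}
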